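\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\cO{\mathcal{O}}
\def\cH{\mathcal{H}}
\def\dbar{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\textbf{Holomorphic affine connections on compact complex manifolds with non-flat tangent bundle}}
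\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether the tangent bundle of a compact complex manifold, if it admits a holomorphic connection, must admit a flat one. This holds for K\"ahler manifolds and for surfaces. We show that it fails in every dimension $n\ge 3$, by constructing threefolds with a holomorphic affine connection and non-zero real first Chern class. We also give a counterexample with trivial canonical bundle, which is a $3$-step nilmanifold, and we prove that no $2$-step nilmanifold is a counterexample. Furthermore, we show that $c_1^k$, which vanishes for $n\le 2k$, can be non-zero for every $n\ge 2k+3$, and that a compact complex manifold with a holomorphic affine connection may carry no flat holomorphic Cartan geometry of any type.
\end{abstract}

{\let\thefootnote\relax\footnotetext{\textbf{Mathematics Subject Classification:} 53C56, 53C05, 32J17, 22E25, 57R20.\\ \textbf{Keywords:} Holomorphic affine connection, flat bundle, Chern class, elliptic bundle, nilmanifold.}}

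\section{Introduction}
Holomorphic affine connections, that is, holomorphic connections on the tangent bundle, exist on few compact complex manifolds. On a compact K\"ahler manifold such a connection forces all real Chern classes to vanish \cite{At}, and the manifold is then finitely covered by a torus \cite{IKO}. Outside the K\"ahler setting there are many more examples. They include Hopf manifolds, Inoue surfaces, elliptic bundles over curves with odd first Betti number \cite{Mae,IKO,Kl}, parallelizable manifolds \cite{Wa}, and Ghys' deformations of the quotients of $\operatorname{SL}(2,\C)$ \cite{Gh}. \par
Some of these manifolds carry connections which are not flat, or not even locally homogeneous \cite{Du}. However, each of them also carries a flat one. By the classification of Inoue, Kobayashi and Ochiai \cite{IKO}, this is true of every compact complex surface with a holomorphic affine connection. In the same direction, Biswas, Dumitrescu and McKay \cite{BDM} point out that every known compact complex manifold with a holomorphic Cartan geometry admits a flat one. \par
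This motivates the following open question, stated by Biswas and Dumitrescu in \cite{BD}: \emph{if the tangent bundle of a compact complex manifold admits a holomorphic connection, does it admit a flat holomorphic connection?} The flat connection is allowed to have torsion. In this article we show that the answer is negative exactly in the dimensions $n\ge 3$. \par
Our approach has a parallel in the work of Andrada, Barberis and Brienza \cite{ABB} on the Obata connection of $2$-step hypercomplex nilmanifolds, where all the known examples were also flat. They obtain a non-flat example as a central extension of a flat one by a vector-valued $2$-form $\mu$, using the full freedom that integrability leaves to $\mu$. For a single complex structure their integrability condition reads $\mu^{0,2}=0$, so that $\mu$ may have both a $(1,1)$-part and a $(2,0)$-part. We exploit the different roles of these two parts. On the torus bundle defined by $\mu$, the form $\mu^{1,1}$ becomes $\dbar$-exact, and this produces holomorphic connections. Their curvature is governed by $\mu^{2,0}$ (Section \ref{sec:bundles}). \par
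In Section \ref{sec:threefolds} we apply this to elliptic bundles over the product of two curves. We obtain threefolds with a torsion-free holomorphic affine connection and with $c_1\neq 0$ in real cohomology (Theorem \ref{thm:threefold}). Their tangent bundle is not flat even as a smooth complex vector bundle, and none of their holomorphic affine connections is locally homogeneous. \par
In Section \ref{sec:nil} we show that the obstruction need not be topological. Every $2$-step complex nilmanifold has flat tangent bundle (Proposition \ref{prop:2step}), but one further central extension gives a counterexample of dimension $6$ with trivial canonical bundle (Theorem \ref{thm:nil}). As in \cite{ABB}, the curvature is controlled by a subspace which contains the image of the relevant operators and lies in their kernel. \par
In Section \ref{sec:chern} we turn to higher Chern classes. On an $n$-fold with a holomorphic affine connection, Chern monomials of degree $k$ vanish when $n\le 2k$. We prove that $c_1^k$ can be non-zero whenever $n\ge 2k+3$, and that no relation among the Chern classes holds in all dimensions (Theorem \ref{thm:chern}). \par
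In the last section we show that in each dimension $n\ge5$ there is a compact complex manifold with a holomorphic affine connection and no flat holomorphic Cartan geometry, whatever the model (Theorem \ref{thm:cartan}).

\section{Preliminaries}\label{sec:prelim}
All manifolds are connected and all dimensions are complex. Chern classes are taken in real cohomology, and finite covers are unramified. \par
Let $V$ be a holomorphic vector bundle on a complex manifold $M$. A connection $\nabla$ on $V$ is \emph{holomorphic} if its connection matrices in holomorphic frames are holomorphic $1$-forms. Equivalently, $\nabla^{0,1}=\dbar$ and the curvature of $\nabla$ has type $(2,0)$.
\begin{definition}
A \emph{holomorphic affine connection} on $M$ is a holomorphic connection on the holomorphic tangent bundle $TM$. A holomorphic vector bundle is \emph{flat} if it admits a holomorphic connection with zero curvature.
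\end{definition}
If a holomorphic affine connection $\nabla$ has torsion $T$, then $\nabla-\frac12T$ is holomorphic and torsion-free. We may therefore ignore the torsion in all our existence statements. \par
By Chern--Weil theory, the Chern classes of a flat bundle vanish. For arbitrary holomorphic connections one has the following weaker statement, which is essentially classical (see \cite{At,IKO}).
\begin{lemma}\label{lem:vanishing}
Let $M$ be a compact complex $n$-fold with a holomorphic affine connection. If $n\le 2k$, then every product of Chern classes of $M$ which lies in $H^{2k}(M,\R)$ is zero.
\end{lemma}
\begin{proof}
Such a class is represented by a closed form $\eta$ of type $(2k,0)$, which is zero if $n<2k$. Let $n=2k$. The class is real, so $\bar\eta$ is cohomologous to $\eta$. Hence $\int_M\eta\wedge\bar\eta=\int_M\eta\wedge\eta=0$, and $\eta=0$.
\end{proof}

A \emph{complex nilmanifold} is a quotient $M=\Gamma\backslash G$ of a simply connected nilpotent Lie group by a lattice, endowed with a left-invariant complex structure $J$. A lattice exists if the Lie algebra $\g$ of $G$ has a basis with rational structure constants \cite{Mal}. We write $\g^1=[\g,\g]$ and $\g_\C=\g^{1,0}\oplus\g^{0,1}$. On invariant vector fields, the $\dbar$-operator of $TM$ is given by
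\begin{equation}\label{eqn:sigma}
\sigma(\bar X)Y=[\bar X,Y]^{1,0},\qquad \bar X\in\g^{0,1},\ Y\in\g^{1,0}.
\end{equation}
This is the adjoint representation of $\g^{0,1}$ on $\g_\C/\g^{0,1}$, so each $\sigma(\bar X)$ is nilpotent. In particular, the invariant forms of top degree $(n,0)$ are holomorphic, and the canonical bundle is trivial. \par
An invariant connection on $TM$ with $\nabla^{0,1}=\dbar$ is the same as a linear map $\rho:\g_\C\to\mathfrak{gl}(\g^{1,0})$ extending $\sigma$. Its curvature is
\[
R(X,Y)=[\rho(X),\rho(Y)]-\rho([X,Y]),
\]
so it is flat if and only if $\rho$ is a representation. We will need the following standard averaging argument.
\begin{lemma}\label{lem:invariant}
Every holomorphic tensor field on a complex nilmanifold is invariant.
\end{lemma}
\begin{proof}
In an invariant frame, such a tensor field is a vector-valued function $s$ on $M$ with $\bar Xs+\hat\sigma(\bar X)s=0$ for all $\bar X\in\g^{0,1}$, where $\hat\sigma$ is the representation induced by $\sigma$ on tensors. Let $s_0$ be the mean value of $s$ with respect to the invariant volume. Invariant vector fields preserve this volume, so integration gives $\hat\sigma(\bar X)s_0=0$. Thus $s-s_0$ solves the same equation and has mean value zero. By Engel's theorem we may assume that $\hat\sigma$ is strictly upper triangular. The last component of $s-s_0$ is then a holomorphic function with mean value zero, so it vanishes. The same argument applies to the other components in turn.
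\end{proof}

\section{Holomorphic connections on elliptic bundles}\label{sec:bundles}
From now on $E$ denotes the elliptic curve $\C/\Z[i]$.
\begin{definition}
Let $\mu$ be a closed complex $2$-form on a complex manifold $B$. An \emph{elliptic bundle with curvature $\mu$} is a holomorphic principal $E$-bundle $q:X\to B$ with an $E$-invariant $(1,0)$-form $\omega$ which restricts to the standard form $dw$ on the fibres and satisfies $d\omega=q^*\mu$.
\end{definition}
Such a bundle exists whenever $\mu$ has periods in $\Z[i]$ and $\mu^{0,2}=0$ (see \cite{Ho} for the general theory). Indeed, $\Re\mu$ and $\Im\mu$ are the curvatures of two circle bundles, whose fibre product $X$ carries a complex connection form $\omega$ with $d\omega=q^*\mu$. We declare $\omega$ and the pull-backs of $(1,0)$-forms to be of type $(1,0)$. This almost complex structure is integrable if and only if $\mu^{0,2}=0$, that is,
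\[
i\mu(U,V)=\mu(JU,V)+\mu(U,JV)+i\mu(JU,JV).
\]
This is the condition of \cite[Lemma 4.1]{ABB}. We will often omit $q^*$ from the notation.

\begin{proposition}\label{prop:bundle}
Let $B$ be a compact K\"ahler manifold, $\kappa$ a closed real $(1,1)$-form with $[\kappa]\ne0$, and $\Omega$ a non-zero holomorphic $2$-form on $B$. Let $q:X\to B$ be an elliptic bundle with curvature $\mu=\kappa-\Omega$. Then:
\begin{enumerate}
\item[$(1)$] if $L$ is a holomorphic line bundle on $B$ with $c_1(L)\in\R[\kappa]$, then $q^*L$ admits a holomorphic connection;
\item[$(2)$] $q^*[\kappa]\neq0$ in $H^2(X,\R)$;
\item[$(3)$] every holomorphic $1$-form on $X$ is closed.
\end{enumerate}
\end{proposition}
\begin{proof}
To prove (1), write $c_1(L)=t[\kappa]$. By the $\partial\dbar$-lemma, $L$ has a Hermitian metric whose Chern connection $D$ has curvature $-2\pi it\kappa$. The connection $q^*D+2\pi it\,\omega$ has $(0,1)$-part $\dbar$, and its curvature $-2\pi it\,\Omega$ has type $(2,0)$.

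To prove (2), suppose that $q^*\kappa=d\varphi$. Averaging over $E$, we may assume that $\varphi=q^*\varphi_0+a\omega+b\bar\omega$, where $a,b$ are functions on $B$. Then
\[
q^*\kappa=q^*(d\varphi_0+a\mu+b\bar\mu)+da\wedge\omega+db\wedge\bar\omega .
\]
It follows that $a$ and $b$ are constant and that $[\kappa]=a[\mu]+b[\bar\mu]$ on $B$. Since $[\Omega]\neq0$, the Hodge components of types $(2,0)$ and $(0,2)$ give $a=b=0$. This contradicts $[\kappa]\ne0$.

To prove (3), let $\varphi$ be a holomorphic $1$-form. In a local trivialization its coefficients are holomorphic along the compact fibres, so $\varphi$ is $E$-invariant. Its value on $\partial_w$ is a constant $a$. Therefore $\varphi=q^*\varphi_0+a\omega$, with $\dbar\varphi_0=-a\kappa$. As $B$ is K\"ahler and $[\kappa]\neq0$, we get $a=0$. Hence $\varphi_0$ is holomorphic, and so it is closed.
\end{proof}

\begin{remark}
Both parts of $\mu$ are needed. If $\Omega=0$, then $q^*\kappa$ is exact and the connection in (1) is flat. If $\kappa=0$, then $\omega$ is a holomorphic connection on the principal bundle, a case studied by Murakami \cite{Mu} when $B$ is a torus. In that case $TX\cong q^*TB\oplus\cO$.
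\end{remark}

\section{Construction of non-flat threefolds}\label{sec:threefolds}
Let $C$ be a compact Riemann surface of genus $g\geq2$. Maehara \cite{Mae} showed that the non-K\"ahler principal elliptic bundles over $C$ have complex affine structures (see also \cite{Kl}). We take the product of such a surface with $E$, and we add a $(2,0)$-form to the curvature of the bundle.

\subsection*{The construction}
Assume that there is a non-constant holomorphic map $f:C\to E$. For instance, $C$ may be a double cover of $E$ branched at $2g-2$ points. Write $C=\Gamma\backslash\cH$, where $\cH$ is the upper half-plane and $\Gamma\subset\operatorname{PSL}(2,\R)$. A lift $F:\cH\to\C$ of $f$ satisfies
\[
F(\gamma\tau)=F(\tau)+p(\gamma),\qquad\gamma\in\Gamma,
\]
for a homomorphism $p:\Gamma\to\Z[i]$. We let $\Gamma$ act on $\cH\times E\times E$ by
\begin{equation}\label{eqn:action}
\gamma\cdot(\tau,z,w)=\Big(\gamma\tau,\ z,\ w+p(\gamma)z+\frac1{2\pi i}\log\gamma'(\tau)\Big).
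\end{equation}
The formula makes sense because $\Z[i]$ is a ring and the last term is well defined modulo $\Z$. By the chain rule it defines an action, which is free, properly discontinuous and cocompact. We set
\[
X_f=\Gamma\backslash(\cH\times E\times E).
\]
The map $(\tau,z,w)\mapsto(\tau,z)$ makes $X_f$ a holomorphic principal $E$-bundle $q:X_f\to C\times E$.

\begin{theorem}\label{thm:threefold}
The compact complex threefold $X_f$ admits a torsion-free holomorphic affine connection, and $c_1(X_f)\neq0$ in $H^2(X_f,\R)$. In particular, $TX_f$ is not flat. \par
Moreover, no holomorphic affine connection on $X_f$ is locally homogeneous.
\end{theorem}
\begin{proof}
We work on the universal cover $\cH\times\C^2$, whose deck transformations are the maps
\[
\delta(\tau,z,w)=\Big(\gamma\tau,\ z+a,\ w+p(\gamma)z+\frac1{2\pi i}\log\gamma'(\tau)+b\Big),\qquad \gamma\in\Gamma,\ a,b\in\Z[i].
\]
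The form $\Omega=dF\wedge dz$ descends to a non-zero holomorphic $2$-form on $C\times E$. We proceed in three steps.
\begin{itemize}
\item \textbf{Step 1}: construction of the connection. \par
Consider the $\C^2$-valued function
\[
u=\begin{pmatrix}u_1\\u_2\end{pmatrix}=e^{-\pi iw}\begin{pmatrix}\tau\\1\end{pmatrix}.
\]
If $\hat\gamma\in\operatorname{SL}(2,\R)$ lifts $\gamma$ and has bottom row $(c,d)$, then $\gamma'(\tau)=(c\tau+d)^{-2}$. Therefore
\[
\delta^*u=e^{-\pi ip(\gamma)z}A_\delta\,u,
\]
where $A_\delta=\pm e^{-\pi ib}\hat\gamma$ is a constant matrix. Define a column $\eta$ of two holomorphic $1$-forms by
\[
\eta=du+\pi iFu\,dz .
\]
Since $\eta_1\wedge\eta_2\wedge dz=-\pi i\,u_2^2\,d\tau\wedge dw\wedge dz$, the forms $\eta_1,\eta_2,dz$ are a coframe. Using $\delta^*F=F+p(\gamma)$, we compute
\[
\delta^*\eta=e^{-\pi ip(\gamma)z}A_\delta\big(du-\pi ip(\gamma)u\,dz+\pi i(F+p(\gamma))u\,dz\big)=e^{-\pi ip(\gamma)z}A_\delta\,\eta .
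\]
Let $\nabla$ be the holomorphic connection on the cotangent bundle given by
\begin{equation}\label{eqn:connection}
\nabla\eta_1=-\pi iF\,dz\otimes\eta_1,\qquad\nabla\eta_2=-\pi iF\,dz\otimes\eta_2,\qquad\nabla dz=0 .
\end{equation}
We have $\delta^*dz=dz$ and
\[
\nabla(\delta^*\eta)=-\pi i\,(F+p(\gamma))\,dz\otimes\delta^*\eta=\delta^*(\nabla\eta).
\]
Hence $\nabla$ descends to $X_f$. Its dual is a holomorphic affine connection, and subtracting half of the torsion gives a torsion-free one.

\item \textbf{Step 2}: $c_1(X_f)\ne0$. \par
Consider the $(1,0)$-form
\[
\omega=dw-F\,dz-\frac1{\pi i}\,\partial\log\Im\tau .
\]
The identity $\Im(\gamma\tau)=|\gamma'(\tau)|\Im\tau$ gives
$\gamma^*(\partial\log\Im\tau)=\partial\log\Im\tau+\frac12d\log\gamma'$, and so $\delta^*\omega=\omega$. Writing $\tau=x+iy$, we obtain
\[
d\omega=\kappa-\Omega,\qquad\kappa=\frac{dx\wedge dy}{2\pi y^2}.
\]
Thus $X_f$ is an elliptic bundle over $C\times E$ with curvature $\kappa-\Omega$. By the Gauss--Bonnet theorem, $[\kappa]=-c_1(C\times E)\neq0$. The vertical bundle of $q$ is trivial, so $c_1(X_f)=-q^*[\kappa]$. This class is non-zero by Proposition \ref{prop:bundle} (2).

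\item \textbf{Step 3}: no connection is locally homogeneous. \par
The connection induced by \eqref{eqn:connection} on the canonical bundle has curvature $-2\pi i\,\Omega$. Any other holomorphic connection on this line bundle differs from it by a holomorphic $1$-form, and has the same curvature by Proposition \ref{prop:bundle} (3). Hence $\Omega$ is preserved by the local automorphisms of any holomorphic affine connection on $X_f$. These cannot act transitively, since $\Omega$ vanishes exactly over the critical points of $f$, which exist because $g\ge2$. \qedhere
\end{itemize}
\end{proof}

\begin{example}
The class $c_1(X_f)$ can also be detected on an explicit cycle. Let $g=3$ and $\deg f=2$, and consider the smooth map $j=(\mathrm{id},i\bar f):C\to C\times E$. Then
\[
\int_Cj^*\Omega=\int_Ci\,df\wedge d\bar f=4=\int_Cj^*\kappa .
\]
So the torus bundle $j^*X_f$ is topologically trivial, and $j$ lifts to a map $C\to X_f$. On this cycle $c_1(X_f)$ takes the value $-4$.
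\end{example}

\begin{corollary}\label{cor:main}
There exists a compact complex $n$-fold whose tangent bundle admits a holomorphic connection but no flat holomorphic connection if and only if $n\geq3$. For $n\geq 3$ it can be chosen so that no finite cover of it, and no deformation of such a cover, has flat tangent bundle.
\end{corollary}
\begin{proof}
Holomorphic connections on curves are flat, and the case $n=2$ follows from \cite{IKO}. For $n\ge3$ take $X_f\times E^{n-3}$. The condition $c_1\ne0$ is preserved by finite covers and by deformations.
\end{proof}

\section{Flatness on complex nilmanifolds}\label{sec:nil}
The tangent bundle of a complex nilmanifold is smoothly trivial, so characteristic classes give no obstruction here. We begin with the $2$-step case. The proof combines the integrability identity behind \cite[Lemma 2.5]{ABB}, which is due to Barberis \cite{Ba}, with the algebra with trivial product used in \cite[Theorem 6.1]{ABB}.

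\begin{proposition}\label{prop:2step}
The tangent bundle of a $2$-step complex nilmanifold is flat.
\end{proposition}
\begin{proof}
Set $\h=(\g^1+J\g^1)^{1,0}$ and
\[
\mathfrak a=\{A\in\mathfrak{gl}(\g^{1,0})\mid A(\g^{1,0})\subset\h\subset\ker A\}.
\]
The product of any two elements of $\mathfrak a$ is zero. We claim that $\sigma$ takes values in $\mathfrak a$. By \eqref{eqn:sigma}, the image of $\sigma(\bar X)$ lies in $\h$. If $Y\in\g^1$, then $Y$ is central, and the integrability of $J$ shows that $\operatorname{ad}_{JY}$ commutes with $J$. Therefore $[\bar X,Y-iJY]=i\operatorname{ad}_{JY}\bar X$ lies in $\g^{0,1}$. Hence $\sigma(\bar X)$ vanishes on $\h$, which proves the claim.

The subspace $\g^{0,1}\cap\g^1_\C$ is central, so $\sigma$ vanishes on it. We can thus extend $\sigma$ to a linear map $\rho:\g_\C\to\mathfrak a$ which is zero on $\g^1_\C$. Since $\mathfrak a$ is abelian, $\rho$ is a representation.
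\end{proof}

\subsection*{A $3$-step example}
Let $(\lambda_1,\lambda_2,\lambda_3)=(1,i,1+i)$. We define a Lie algebra $\g$ with a complex structure by a basis of $(1,0)$-forms $\zeta^1,\zeta^2,\zeta^3,\varphi^1,\varphi^2,\varphi^3$ and the structure equations
\begin{equation}\label{eqn:structure}
\begin{split}
&d\zeta^1=d\zeta^2=d\zeta^3=0,\qquad d\varphi^1=\sum_{j=1}^3\lambda_j\,\zeta^j\wedge\bar\zeta^j,\\
&d\varphi^2=-\zeta^1\wedge\zeta^2+\sum_{j=1}^3\bar\lambda_j\,\zeta^j\wedge\bar\zeta^j,\qquad d\varphi^3=\zeta^1\wedge\psi,
\end{split}
\end{equation}
where $\psi=\bar\varphi^1+\varphi^2$. We have
\begin{equation}\label{eqn:psi}
d\psi=-\zeta^1\wedge\zeta^2,
\end{equation}
so $d^2=0$. Relations of the type \eqref{eqn:psi} are familiar from the study of the Fr\"olicher spectral sequence of nilmanifolds \cite{CFG}. The complex structure is integrable because \eqref{eqn:structure} contains no term of type $(0,2)$. The Lie algebra $\g$ is $3$-step nilpotent, and it is the central extension of a $2$-step one by the form $\mu=\zeta^1\wedge\psi$. All the coefficients lie in $\Z[i]$, so the corresponding simply connected Lie group $G$ admits lattices.

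\begin{theorem}\label{thm:nil}
For any lattice $\Gamma\subset G$, the $6$-dimensional complex nilmanifold $M=\Gamma\backslash G$ has trivial canonical bundle and admits an invariant holomorphic affine connection, but $TM$ is not flat.
\end{theorem}
\begin{proof}
Let $Z_1,Z_2,Z_3,W_1,W_2,W_3$ be the dual basis of $\g^{1,0}$. Set $\h=\operatorname{span}\{W_1,W_2,W_3\}$ and $m_j=\lambda_jW_1+\bar\lambda_jW_2$. Then $m_3=m_1+m_2$, and any two of the $m_j$ form a basis of $\operatorname{span}\{W_1,W_2\}$. Up to conjugation and skew-symmetry, the non-zero brackets are
\begin{equation}\label{eqn:brackets}
[\bar Z_j,Z_j]=m_j-\bar m_j,\qquad[Z_1,Z_2]=W_2,\qquad[\bar W_1,Z_1]=[W_2,Z_1]=W_3 .
\end{equation}
We write $\zeta\otimes m$ for the operator $v\mapsto\zeta(v)m$. By \eqref{eqn:sigma},
\[
S_j:=\sigma(\bar Z_j)=\zeta^j\otimes m_j,\qquad S_0:=\sigma(\bar W_1)=\zeta^1\otimes W_3,\qquad\sigma(\bar W_2)=\sigma(\bar W_3)=0 .
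\]
We will use the following elementary fact about an operator $A$ and a non-zero operator $\zeta\otimes m$:
\begin{equation}\label{eqn:rankone}
[A,\zeta\otimes m]=0\quad\Longrightarrow\quad Am=cm\ \text{ and }\ \zeta\circ A=c\,\zeta\ \text{ for some }c\in\C .
\end{equation}
\begin{itemize}
\item \textbf{Step 1}: construction of the connection. \par
The invariant connection with connection form $\sum_{j=1}^3\bar\zeta^j\,S_j+\psi\,S_0$ has $(0,1)$-part $\sigma$. Each of $S_0,\dots,S_3$ has image in $\h$ and vanishes on $\h$, so all their products are zero. By \eqref{eqn:psi}, the curvature is $-(\zeta^1\wedge\zeta^2)\,S_0$. It has type $(2,0)$, so the connection is holomorphic.

\item \textbf{Step 2}: if $TM$ is flat, then $\sigma$ extends to a representation $\rho$ of $\g_\C$ by nilpotent operators. \par
A flat holomorphic connection differs from the connection of Step 1 by a holomorphic tensor field. By Lemma \ref{lem:invariant} it is invariant, so it is given by a representation $\rho$ extending $\sigma$. Since $\g_\C$ is nilpotent, $\g^{1,0}$ is the direct sum of the generalized weight spaces of $\rho$, and these are $\rho$-invariant.

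The projection $\Pi$ onto one of them commutes with $S_0,\dots,S_3$. Let $c_0,\dots,c_3$ be the corresponding constants in \eqref{eqn:rankone}. The relation $m_3=m_1+m_2$ gives $c_1=c_2=c_3$. Also $c_0=c_1$, because $S_0$ and $S_1$ involve the same form $\zeta^1$. Hence $\Pi-c_1\mathrm{Id}$ vanishes on $\h$ and has image in $\h$. So $\Pi$ has a single eigenvalue, and $\Pi=\mathrm{Id}$.

There is therefore only one weight, namely $\chi=\frac16\operatorname{tr}\rho$. It vanishes on $\g^1_\C$ and on $\g^{0,1}$, and we may replace $\rho$ by $\rho-\chi\,\mathrm{Id}$.

\item \textbf{Step 3}: for $\rho$ as in Step 2, the operators $B_j=\rho(Z_j)$ have image in $\h$, and $\rho(W_2)=S_0$. \par
By \eqref{eqn:brackets}, $B_j$ commutes with $S_l$ for $l\in\{1,2,3\}\setminus\{j\}$, and $B_2$ commutes with $S_0$. As the $B_j$ are nilpotent, \eqref{eqn:rankone} gives
\begin{equation}\label{eqn:B}
B_jW_1=B_jW_2=0,\qquad B_2W_3=0,\qquad\zeta^l\circ B_j=0\quad(l\neq j).
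\end{equation}
Setting $\xi_j=\zeta^j\circ B_j$, we obtain
\begin{equation}\label{eqn:xi}
\rho(m_j-\bar m_j)=[S_j,B_j]=\xi_j\otimes m_j .
\end{equation}
Since $m_3=m_1+m_2$, this yields $\xi_3\otimes(m_1+m_2)=\xi_1\otimes m_1+\xi_2\otimes m_2$, and so $\xi_1=\xi_2=\xi_3=:\xi$. By \eqref{eqn:B}, $\xi=\zeta^2\circ B_2$ vanishes on $\h$. Hence $\xi=\sum_la_l\zeta^l$, and $\xi\circ B_j=a_j\xi$. The nilpotency of the $B_j$ now forces $\xi=0$.

Thus $\zeta^l\circ B_j=0$ for all $l$ and $j$, which is the first claim. The second follows from \eqref{eqn:xi} and the identity
\[
(m_1-\bar m_1)+i(m_2-\bar m_2)=2(W_2-\bar W_1).
\]

\item \textbf{Step 4}: conclusion. \par
By Step 3 and \eqref{eqn:B} we have $B_2B_1=0$. Therefore
\[
S_0=\rho(W_2)=[B_1,B_2]=B_1B_2,
\]
and so $W_3=S_0Z_1\in B_1(\h)$. On the other hand, $B_1$ is nilpotent, preserves $\h$, and vanishes on the hyperplane $\operatorname{span}\{W_1,W_2\}$ of $\h$. Hence $B_1(\h)\subset\operatorname{span}\{W_1,W_2\}$, a contradiction. \qedhere
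\end{itemize}
\end{proof}

\section{Higher Chern classes}\label{sec:chern}
We now examine how far Lemma \ref{lem:vanishing} is from being optimal. We first construct line bundles with a holomorphic connection and with $c_1^k\neq0$, and then we realize them inside a tangent bundle.

\subsection*{Line bundles on $2$-step nilmanifolds}
On the torus $E^{2k}$, with coordinates $z_1,\dots,z_{2k}$, consider for $j=1,\dots,k$ the forms
\[
\kappa_j=\frac i2\,(dz_{2j-1}\wedge d\bar z_{2j-1}+dz_{2j}\wedge d\bar z_{2j}),\qquad\Omega_j=dz_{2j-1}\wedge dz_{2j}.
\]
Set $\kappa=\sum_j\kappa_j$ and $\Omega=\sum_j\Omega_j$, so that $\kappa,\Re\Omega,\Im\Omega$ are the K\"ahler forms of the flat hyperk\"ahler structure. The form $\mu=\kappa-\Omega$ has periods in $\Z[i]$. Let $q:N_k\to E^{2k}$ be an elliptic bundle with curvature $\mu$. The coframe $dz_1,\dots,dz_{2k},\omega$ has the structure equations of a $2$-step nilpotent Lie algebra, so $N_k$ is a $2$-step complex nilmanifold of dimension $2k+1$. \par
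We denote by $L_k$ the pull-back to $N_k$ of a holomorphic line bundle on $E^{2k}$ with first Chern class $-[\kappa]$.

\begin{lemma}\label{lem:Lk}
The line bundle $L_k$ admits a holomorphic connection, and $c_1(L_k)^k\neq0$.
\end{lemma}
\begin{proof}
The first claim is Proposition \ref{prop:bundle} (1). For the second, set $\beta_j=\kappa_j+\Re\Omega_j$. Since $\kappa_j\wedge\Omega_j=\Omega_j^2=0$ and $\Omega_j\wedge\bar\Omega_j=2\kappa_j^2$, we have
\[
\beta_j\wedge(\kappa_j-\Omega_j)=0,\qquad\beta_j\wedge\kappa_j=\kappa_j^2 .
\]
Hence the wedge product of the real form $\beta_1\wedge\dots\wedge\beta_k$ with $\mu$, and so with $\bar\mu$, is zero. It follows that
\begin{equation}\label{eqn:Theta}
\Theta_k=\beta_1\wedge\dots\wedge\beta_k\wedge i\,\omega\wedge\bar\omega
\end{equation}
is a closed real form on $N_k$. Moreover,
\[
\kappa^k\wedge\Theta_k=k!\,\kappa_1^2\wedge\dots\wedge\kappa_k^2\wedge i\,\omega\wedge\bar\omega
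\]
is a positive volume form. By Stokes' theorem, $\kappa^k$ is not exact on $N_k$.
\end{proof}

\subsection*{Hopf bundle construction}
The next lemma plays the role of the semidirect product construction of \cite[Proposition 4.4]{ABB}, with the representation replaced by a connection which need not be flat.

\begin{lemma}\label{lem:hopf}
Let $M$ be a compact complex manifold with a holomorphic affine connection, and let $L$ be a line bundle on $M$ with a holomorphic connection. Then there are a compact complex manifold $Y$ of dimension $\dim M+2$ with a holomorphic affine connection, and a holomorphic embedding $s:M\to Y$, such that
\[
s^*TY\cong TM\oplus L\oplus\cO .
\]
\end{lemma}
\begin{proof}
Let $r:V\to M$ be the total space of $L\oplus\cO$. Let $Y$ be the quotient of the complement of the zero section by the homothety $v\mapsto2v$. It is a bundle of Hopf surfaces over $M$, so it is compact.

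The connection on $L$ and the trivial connection on $\cO$ define a holomorphic horizontal distribution on $V$, which is invariant under homotheties. This gives a holomorphic splitting
\[
TV\cong r^*TM\oplus r^*(L\oplus\cO).
\]
We endow each summand with the pull-back connection. The homothety acts as the identity on the first summand and as multiplication by $2$ on the second, so this connection descends to $Y$. Finally, let $s$ be induced by the section $(0,1)$ of $L\oplus\cO$.
\end{proof}

By Proposition \ref{prop:2step} and Lemma \ref{lem:Lk}, we may apply Lemma \ref{lem:hopf} to $(N_k,L_k)$. We denote the resulting manifold, of dimension $2k+3$, by $Y_k$.

\begin{theorem}\label{thm:chern}
Let $k\geq1$.
\begin{enumerate}
\item[$(1)$] For every $n\geq\min\{3k,2k+3\}$ there is a compact complex $n$-fold with a holomorphic affine connection and $c_1^k\ne0$.
\item[$(2)$] There is a compact complex manifold with a holomorphic affine connection whose Chern monomials of degree at most $k$ are linearly independent in real cohomology.
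\end{enumerate}
\end{theorem}
\begin{proof}
Since $TN_k$ is flat, the total Chern class of $Y_k$ satisfies
\begin{equation}\label{eqn:total}
s^*c(Y_k)=1+c_1(L_k).
\end{equation}
By Lemma \ref{lem:Lk}, $c_1(Y_k)^k\neq0$. By the K\"unneth formula, $c_1^k$ is also non-zero on the product of $k$ copies of $X_f$. Taking products with tori, we obtain (1).

For (2), consider the product of $k$ copies of $Y_k$, and restrict its Chern classes to the product of $k$ copies of $N_k$. By \eqref{eqn:total}, $c_j$ restricts to the $j$-th elementary symmetric polynomial in $x_1,\dots,x_k$, where $x_l$ is the class $c_1(L_k)$ of the $l$-th factor. The monomials $x_1^{a_1}\cdots x_k^{a_k}$ with all $a_l\le k$ are linearly independent, by Lemma \ref{lem:Lk} and the K\"unneth formula. The statement follows because the elementary symmetric polynomials are algebraically independent.
\end{proof}

\begin{corollary}
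The $7$-fold $Y_2$ has a holomorphic affine connection, but it is not homeomorphic to any smooth manifold whose real tangent bundle admits a flat connection.
\end{corollary}
\begin{proof}
By \eqref{eqn:total}, the Pontryagin class $p_1=c_1^2-2c_2$ of $Y_2$ restricts to $c_1(L_2)^2\neq0$. Rational Pontryagin classes vanish for flat bundles, and they are invariant under homeomorphisms \cite{No}.
\end{proof}

\section{Finale}
Flatness of $TM$ can be weakened by asking only that $TM$ be a quotient of a flat bundle. This weaker property holds in two important situations. \par
First, let $M$ carry a holomorphic Cartan geometry modelled on a complex homogeneous space $G/H$, with principal $H$-bundle $P$. Then $TM=P\times_H(\g/\h)$ is a quotient of $P\times_H\g$, and the latter bundle is flat when the geometry is flat \cite{Sh}. Second, let $M$ carry a locally homogeneous rigid holomorphic geometric structure. Then its local Killing fields form a local system of finite rank \cite{Gr}, which spans $TM$. \par
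We show that a holomorphic affine connection does not imply even this weaker property.

\begin{theorem}\label{thm:cartan}
For $n\geq5$, the compact complex $n$-fold $M=Y_1\times E^{n-5}$ admits a holomorphic affine connection, but on no finite cover of $M$ is the tangent bundle a quotient of a flat bundle. \par
In particular, no finite cover of $M$ admits a flat holomorphic Cartan geometry, for any model, or a locally homogeneous rigid holomorphic geometric structure.
\end{theorem}
\begin{proof}
Assume that the tangent bundle of some finite cover is a quotient of a flat bundle. By Lemma \ref{lem:hopf}, $L_1$ is a direct summand of the restriction of $TM$ to $s(N_1)\times\{0\}$. So there are a finite cover $N'$ of $N_1$, a flat bundle $V$ on $N'$ and a non-zero holomorphic map $V\to L'$, where $L'$ is the pull-back of $L_1$.

The group $\pi_1(N')$ is nilpotent. By the Lie--Kolchin theorem, after passing to a further finite cover we may assume that the monodromy of $V$ is triangular. Then $V$ has a filtration whose successive quotients are flat line bundles. The first term of the filtration on which $V\to L'$ is non-zero gives a non-zero map $\Lambda\to L'$, where $\Lambda$ is a flat line bundle. Its zero divisor $D$ is effective, possibly empty, and has class $c_1(L')=-[\kappa]$.

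We now use the closed form $\Theta_1$ of \eqref{eqn:Theta}, pulled back to $N'$. Its component of type $(2,2)$ is $\kappa\wedge i\,\omega\wedge\bar\omega$, a product of semipositive $(1,1)$-forms. Therefore
\[
0\le\int_D\Theta_1=-\int_{N'}\kappa\wedge\Theta_1<0,
\]
which is a contradiction.
\end{proof}

Lemma \ref{lem:vanishing} and Theorem \ref{thm:chern} determine exactly the dimensions in which a holomorphic affine connection forces $c_1=0$. For monomials of degree $k\geq2$ they leave at most two dimensions undecided, which suggests the following question.
\begin{question}
Let $k\geq2$. Is there a compact complex manifold of dimension $2k+1$ with a holomorphic affine connection and a non-zero Chern monomial of degree $k$?
\end{question}

\end{document}
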